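\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\G}{{\rm G}}
\newcommand{\B}{{\rm B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ov}{\overline}

\title{Positive coproducts for duals of semisimple Poisson-Lie groups and for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
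\maketitle

\begin{abstract}
Shen constructed a basis of the coordinate ring of the dual Poisson-Lie group $\G^\ast$ from Weyl orbit sums of theta functions on a punctured disk, and showed that multiplication is positive in this basis. We prove that the coproduct is positive as well. In every Lie type, the basis lifts to a braid invariant basis of the quantum group in which both the product and the coproduct have coefficients in $\N[q^{\pm1/d}]$. The main step is to show that each orbit sum becomes a single theta function when the puncture is split in two.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G$ be a complex semisimple group of adjoint type, and let $\G^\ast\subset \B_+\times\B_-$ be its dual for the standard Poisson-Lie structure. The ring $\cO(\G^\ast)$ has a product and, through the group law, a coproduct. We aim to find a basis in which both are positive, and to quantize it. Our constructions turn products of groups into tensor products, so we assume that $\G$ is simple.

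Let $\odot_\nu$ be a disk with $\nu$ punctures and two marked boundary points. Let $\sP_\nu=\sP_{\G,\odot_\nu}$ be the corresponding moduli space of $\G$-local systems of Goncharov and Shen \cite{GS}. Shen \cite[Theorems 1.2 and 1.3]{Sh1} proved that
\begin{equation}\label{shen}
\cO(\G^\ast)\cong \cO(\sP_1)^W\big/\,\mathcal I
\end{equation}
as Poisson algebras, where $W$ is the Weyl group and the ideal $\mathcal I$ sets the outer monodromy to $1$. He deduced that the $W$-orbit sums of the theta functions of \cite{GHKK} give a braid invariant basis $\ov\Theta$ of $\cO(\G^\ast)$ with positive multiplication. Our first result extends the positivity to the group law.

\begin{theorem}\label{main1}
For every $\theta\in\ov\Theta$ there are non-negative integers $c_\theta^{\theta',\theta''}$ such that
\[
\theta(xy)=\sum_{\theta',\theta''\in\ov\Theta}c_\theta^{\theta',\theta''}\,\theta'(x)\,\theta''(y),\qquad \forall x,y\in\G^\ast .
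\]
\end{theorem}

Theorem \ref{main1} is the case $q=1$ of the next statement. Let ${\bf U}_q(\mathfrak g)$ be the $\Z[q^{\pm1/d}]$-form of the quantum group spanned by the rescaled PBW basis (Section \ref{sec.qg}).

\begin{theorem}\label{main2}
In every Lie type, $\ov\Theta$ lifts to a basis ${\bf\Theta}$ of ${\bf U}_q(\mathfrak g)$ with the following properties.
\begin{enumerate}
\item The structure coefficients of the coproduct lie in $\N[q^{\pm1/d}]$.
\item The structure coefficients of the product lie in $\N[q^{\pm1/d}]$.
\item Lusztig's braid group action permutes ${\bf\Theta}$.
\end{enumerate}
\end{theorem}

In types ADE, the basis ${\bf\Theta}$ and properties 2 and 3 are due to Shen \cite{Sh2}, who used the quantum theta functions of Davison and Mandel \cite{DMa}. The main content of Theorem \ref{main2} is property 1, which is not treated in \cite{Sh1,Sh2} for any type. For positivity of both operations in a different algebra, the modified quantum group of symmetric type, see Fang and He \cite{FH}.

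Let ${\bf D}$ be the Drinfeld double, so that ${\bf U}_q(\mathfrak g)={\bf D}/\mathcal I$. The constructions of \cite{SS,Ip,GS} give homomorphisms $\kappa_\nu:{\bf D}\to\cO_q(\sP_\nu)$. Geometrically, the coproduct first splits the puncture by $\kappa_2\kappa_1^{-1}$, and then cuts $\odot_2$ into two copies of $\odot_1$. Cutting is positive for general reasons. Splitting is not a cluster map, and it is not even defined on individual theta functions of $\sP_1$. We determine it on the orbit sums.

\begin{theorem}\label{main3}
The map $\kappa_2\kappa_1^{-1}$ takes every $W$-orbit sum of quantum theta functions of $\sP_1$ to a single quantum theta function of $\sP_2$. Hence ${\bf U}_q(\mathfrak g)$ is the quotient by $\mathcal I$ of a subalgebra of $\cO_q(\sP_2)$ spanned by theta functions.
\end{theorem}

At $q=1$ this is a version of \eqref{shen} that involves no Weyl group. For ${\rm PGL}_2$, theta functions are bracelets by Mandel and Qin \cite{MQ}, and Theorem \ref{main3} can be read off from that description. Our proof uses no model for the theta functions. We show that the scattering diagram of $\odot_1$ is, up to central walls, a local piece of the diagram of $\odot_2$. We then show that no wall separates this piece from the relevant tropical points.

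Outside types ADE, we need extensions of the positivity theorem of \cite{DMa} and of the description of $\kappa_1({\bf D})$ in \cite{Sh2}. These are Propositions \ref{pos} and \ref{basis}, and we include their proofs.

\section{Preliminaries}

\subsection{Quantum cluster Poisson algebras}

Let $\Sigma$ be a seed with skew-symmetric matrix $\widehat\varepsilon$ and multipliers $d_k$, as in \cite[\S2]{Sh1}. Let $d$ be twice the least common multiple of the $d_k$. Set
\[
v=q^{1/d},\qquad R=\Z[v^{\pm1}],\qquad R_+=\N[v^{\pm1}].
\]
Let $\Lambda$ be the lattice with a basis $\{e_j\}$ indexed by the vertices of $\Sigma$. We assume that $\omega(e_i,e_j)=d\,\widehat\varepsilon_{ij}$ is integral. For mutable $k$, the \emph{level} $\ell_k=d/d_k$ divides $\omega(\Lambda,e_k)$. Write $m^\vee=\omega(m,\cdot)$.

The quantum torus has an $R$-basis $\{X^m\}_{m\in\Lambda}$ with $X^mX^{n}=v^{\omega(m,n)}X^{m+n}$. It has an automorphism $\iota:X^m\mapsto X^{-m}$, and an anti-involution $\ast$ that fixes $X^m$ and inverts $v$. We write $[X^m]f$ for a coefficient of $f$, and $\ov f$ for the value of $f$ at $v=1$.

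Consider the series
\[
\Psi^0_u(x)=\prod_{a\ge0}(1-u^{2a+1}x)^{-1},\qquad \Psi^1_u(x)=\prod_{a\ge0}(1+u^{2a+1}x)
\]
in $\Q(u)[[x]]$, and put $\Psi_k=\Psi^1_{v^{\ell_k}}(X^{e_k})$. For a fixed mutable $k$, let
\[
r(m)=\omega(m,e_k)/\ell_k,\qquad m^\sharp=m+\max\{r(m),0\}\,e_k .
\]
The mutated seed $\Sigma'$ has the basis $e_k'=-e_k$, $e_j'=e_j^\sharp$ $(j\ne k)$. An element with expansion $f$ in $\Sigma$ has expansion $f'=\Ad(\Psi_k)f$ in $\Sigma'$ \cite{FG2}. The algebra $\cO_q(\Sigma)$ consists of the elements that are Laurent polynomials in all seeds.

\subsection{Theta functions}

We use the description of scattering diagrams by factorizations, due to Kontsevich and Soibelman \cite{KS}; see also \cite[\S1.2]{GHKK}.

Let $\Lambda^\oplus$ be the monoid spanned by the mutable $e_k$, let $\Lambda^+=\Lambda^\oplus\setminus\{0\}$, and let $|m|$ be the sum of the mutable coordinates of $m$. The group $\cG$ of series $1+\sum_{n\in\Lambda^+}c_nX^n$ over $\Q(v)$ acts by conjugation on series supported on finitely many translates of $\Lambda^\oplus$. We often compute \emph{up to order $K$}, discarding the $X^n$ with $|n|>K$ from elements of $\cG$. We then write $\equiv$.

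For $y\in{\rm Hom}(\Lambda,\mathbb R)$, every $h\in\cG$ factors uniquely as $h=h_+^yh_0^yh_-^y$, where $y$ is respectively positive, zero and negative on the nonzero exponents of the factors. For $y'$ close enough to $y$, depending on $K$, uniqueness gives
\begin{equation}\label{local}
h_0^{y'}\equiv(h_0^y)_0^{y'},\qquad h_-^{y'}\equiv(h_0^y)_-^{y'}\,h_-^y .
\end{equation}
If $\omega(m,n)=0$, then $X^m$ occurs in no commutator $[X^n,f]$. Hence, for $h,h'\in\cG$ supported on $\ker m^\vee$,
\begin{equation}\label{inv}
[X^m]\Ad(h)f=[X^m]f,\qquad [X^m]\log(hh')=[X^m](\log h+\log h').
\end{equation}

By induction on $|n|$, there is a unique $g\in\cG$ such that
\begin{equation}\label{defg}
\sum_{n\in\Lambda^+}\big([X^n]\log g_0^{n^\vee}\big)X^n=\sum_k\log\Psi_k .
\end{equation}
Suppose that a path crosses exactly one of the hyperplanes $n^\perp$, $|n|\le K$, at a point $z$. We call $g_0^z$ a \emph{wall}. By \eqref{local}, passing from $y(n)>0$ to $y(n)<0$ multiplies $g_-^y$ on the left by this wall. Put
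\[
f_y=\Ad(g_-^y)f,\qquad a_m(f)=[X^m]f_{m^\vee}.
\]
By \eqref{local} and \eqref{inv}, for every $y$ we have
\begin{equation}\label{far}
a_m(f)=[X^m]f_{y+tm^\vee}\qquad (t\gg0).
\end{equation}
The \emph{theta function} $\theta_m$ is the unique series supported on $m+\Lambda^\oplus$ with $a_{m'}(\theta_m)=\delta_{m,m'}$. Thus $f=\sum a_m(f)\theta_m$. Following the ray in \eqref{far} back to $y$ and iterating gives the usual sum over broken lines. So these are the theta functions of \cite{GHKK} at $v=1$, and those of \cite{DMa} for equal multipliers. Let $\Theta(\Sigma)$ be the set of those that are Laurent polynomials.

The next proposition is standard in these two cases. Its proof is adapted from \cite[Theorem 1.24]{GHKK}.

\begin{proposition}\label{std}
\begin{enumerate}
\item We have $\theta_m^\ast=\theta_m$. If all mutable $k$ satisfy $\omega(m,e_k)\ge0$, then $\theta_m=X^m$. If all satisfy $\omega(m,e_k)\le0$, then $\Ad(g)\theta_m=X^m$. If all satisfy $\omega(m,e_k)=0$, then $X^m\theta_{m'}=v^{\omega(m,m')}\theta_{m+m'}$.
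\item Mutation gives a bijection $\Theta(\Sigma)\to\Theta(\Sigma')$, $\theta_m\mapsto\theta'_{m^\sharp}$. In particular $\Theta(\Sigma)$ lies in $\cO_q(\Sigma)$ and is permuted by quasi-cluster transformations.
\item Let $\varphi,\psi\in\cO_q(\Sigma)$. If $\Ad(g)\varphi=\iota\psi$ holds in one seed, then it holds in every seed.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The automorphism $h\mapsto(h^\ast)^{-1}$ of $\cG$ respects factorizations and fixes each $\Psi_k$. So it fixes $g$, and $\theta_m^\ast=\theta_m$. Now let $n\in\Lambda^+$ and $y=(m+n)^\vee$, so that $y(n)=\omega(m,n)$. Then $a_{m+n}(X^m)$ vanishes unless $y(n)<0$. Similarly,
\[
a_{m+n}(\Ad(g)^{-1}X^m)=[X^{m+n}]\Ad(g_+^y)^{-1}X^m
\]
vanishes unless $y(n)>0$. The last claim holds because $X^m$ then commutes with $\cG$ and $m^\vee$ vanishes on $\Lambda^+$.

2. Write $\Psi=\Psi_k$, $\Psi'=\iota\Psi$ and $\tau(m)=m+r(m)e_k$. On a line $m+\Z e_k$ with $r(m)\geq0$, the operator $\Ad\Psi$ multiplies by a polynomial in $X^{e_k}$ of degree $r(m)$ with constant term $1$. For $r(m)\le0$ its inverse multiplies by such a polynomial of degree $-r(m)$. As rational maps, $\Ad\Psi'\circ\Ad\Psi=\tau$.

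Grade $\Lambda$ by the sum of the mutable coordinates other than the $k$th. Call a series $f$ with degrees bounded below \emph{regular} if all homogeneous components of $f$ and $f'=\Ad(\Psi)f$ are Laurent polynomials. Let $\phi(f)$ agree with $f$ where $r\ge0$, and with $f'$ where $r<0$. The components of $\phi(f)$ are arbitrary Laurent polynomials, and they determine $f$. Moreover:
\begin{itemize}
\item if $\phi(f)$ is supported on $m+\Lambda^\oplus$, then so are $f$ and $f'$;
\item if $\sharp$ maps the support of $\phi(f)$ into $m^\sharp+\Lambda'^{\oplus}$, then $\tau f$ and $f'$ are supported there.
\end{itemize}

For regular $B=1+(\text{terms of positive degree})$, put $A=\Ad(\Psi)B$ and
\[
c(B)=\sum_{r(n)\ge0}\big([X^n]\log B_0^{n^\vee}\big)X^n+\sum_{r(n)<0}\big([X^n]\log A_0^{n^\vee}\big)X^n .
\]
In each positive degree, $c(B)-\phi(B)$ is a Laurent polynomial determined by the terms of lower degree. Its exponents are sums of exponents of those terms, taken from $B$ where $r\ge0$ and from $A$ where $r<0$. So we can solve $c(B)=\sum_{j\ne k}\log\Psi_j$ degree by degree. The same induction gives $A,B\in\cG$ and $A,\tau B\in\cG'$.

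The element $h=\Psi B=A\Psi$ satisfies
\[
(h_0^y,h_-^y)=\begin{cases}(B_0^y,\ B_-^y)&y(e_k)>0,\\ (\Psi B_0^y,\ B_-^y)=(A_0^y\Psi,\ \Psi^{-1}A_-^y\Psi)&y(e_k)=0,\\ (A_0^y,\ A_-^y\Psi)&y(e_k)<0.\end{cases}
\]
The same holds for $h'=\Psi'A=\tau(B)\Psi'$, with $(\Psi',A,\tau B,-e_k)$ in place of $(\Psi,B,A,e_k)$. Together with \eqref{inv}, this shows that $h$ and $h'$ satisfy \eqref{defg} for $\Sigma$ and $\Sigma'$. Thus $g=A\Psi$ and $g'=\Psi'A$.

Let $f$ be regular, with $f$ and $f'$ in the completions for $\Sigma$ and $\Sigma'$. By the same formulas, $a_n(f)$ and $a'_{n^\sharp}(f')$ both equal $[X^n]\Ad(B_-^{n^\vee})f$ if $r(n)\ge0$, and both equal $[X^n]\Ad(A_-^{n^\vee})f'$ if $r(n)<0$. Solving degree by degree as before, we find a regular $f$ for which these expressions are $\delta_{m,n}$. It is supported on $m+\Lambda^\oplus$, and $f'$ is supported on $m^\sharp+\Lambda'^\oplus$. Therefore $f=\theta_m$ and $f'=\theta'_{m^\sharp}$. One is finite if and only if the other is.

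3. We have $\Ad(g)\varphi=\Ad(A)\varphi'$, $\Ad(g')\varphi'=\Ad(\Psi')\Ad(A)\varphi'$ and $\iota\psi'=\Ad(\Psi')\iota\psi$.
\end{proof}

From now on we assume that \emph{the multipliers are all equal, or take two values whose ratio is a prime}. This holds for $\sP_\nu$, where the ratio is $1$, $2$ or $3$.

\begin{proposition}\label{pos}
For every $y$, the operator $\Ad(g_-^y)$ is defined over $R$, and the coefficients of $(\theta_m)_y$ lie in $R_+$.
\end{proposition}

For equal multipliers this is the theorem of \cite{DMa}. It fails for the multipliers $2,3$ \cite{CFM}. We prove it in Section \ref{sec.pos}. Call $f$ \emph{theta-positive} if every $a_m(f)$ lies in $R_+$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Products of theta functions are theta-positive. If $\theta$ occurs in a theta-positive $f$, then the support of $\theta_y$ lies in that of $\ov{f_y}$. In particular, a theta-positive Laurent polynomial is a finite combination of elements of $\Theta(\Sigma)$.
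\item Let $\Sigma^\circ$ be obtained by freezing some vertices. Every $\theta_m\in\Theta(\Sigma)$ is theta-positive for $\Sigma^\circ$. If it is supported on $m+(\Lambda^{\circ})^{\oplus}$, then it equals $\theta_m^\circ$.
\item If $f=f^\ast$ is theta-positive and $\ov f$ is a sum of distinct $\ov\theta_m$, then $f$ is the sum of the same $\theta_m$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1 follows from $(ff')_y=f_yf'_y$ and the absence of cancellation.

For part 2, setting the newly frozen variables to zero maps $g$ to $g^\circ$, by \eqref{defg}. This gives the second claim. It also gives $a_n^\circ(f)=[X^n]f_y$, where $y$ is $n^\vee$ plus a large multiple of the sum of the newly frozen coordinates. This gives the first claim.

For part 3, a $\ast$-invariant element of $R_+$ with value $0$ or $1$ at $v=1$ is $0$ or $1$.
\end{proof}

\subsection{Quantum groups}\label{sec.qg}

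Let $(C_{ij})$ be the Cartan matrix, and let $q_i=q^{1/d_i}$, so that $q_i^{C_{ij}}$ is symmetric. The double $\cD$ is the $\Q(v)$-algebra generated by $E_i,F_i$ and commuting invertible $K_i,K_i'$, with the following relations. Conjugation by $K_i$ or by $K_i'^{-1}$ multiplies $E_j$ by $q_i^{C_{ij}}$ and $F_j$ by $q_i^{-C_{ij}}$. Further,
\begin{equation}\label{serre}
[E_i,F_j]=\delta_{ij}(q_i-q_i^{-1})(K_i'-K_i),\qquad \prod_{s=0}^{c}({\sf R}-q_i^{c-2s}{\sf L})\,E_j=0\quad(i\ne j),
\end{equation}
where $c=-C_{ij}$ and ${\sf L},{\sf R}$ are left and right multiplication by $E_i$. The last relation is also imposed on the $F$'s. The coproduct makes $K_i,K_i'$ group-like, and
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i'+1\otimes F_i .
\]
The anti-involution $\ast$ fixes the generators and inverts $v$. We give $E_i$ the weight $(\alpha_i,0)$, $F_i$ the weight $(0,\alpha_i)$, and $K_i,K_i'$ the weight $(\alpha_i,\alpha_i)$.

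We normalize Lusztig's automorphisms $T_i$ so that they commute with $\ast$, as in \cite{BG}. They act on the $K_j$ and $K_j'$ by the reflection $s_i$, and
\begin{equation}\label{Ti}
T_iE_i=q_i^{-1}K_i^{-1}F_i,\qquad T_iF_i=q_iE_iK_i'^{-1},\qquad T_iE_j=q_i^{c/2}\prod_{s=1}^{c}\frac{{\sf R}-q_i^{c-2s}{\sf L}}{q_i^s-q_i^{-s}}\,E_j .
\end{equation}
The last formula also holds for the $F$'s.

Fix a reduced word $(i_1,\dots,i_N)$ of $w_0$. The \emph{root vectors} are $T_{i_1}\cdots T_{i_{s-1}}E_{i_s}$ and $T_{i_1}\cdots T_{i_{s-1}}F_{i_s}$. The \emph{PBW monomials} are the ordered monomials in the root vectors and the $K_i^{\pm1},K_i'^{\pm1}$. They form a basis of $\cD$. Let ${\bf D}$ be their $R$-span, let $\mathcal I=(K_iK_i'-1)_i$, and let ${\bf U}_q(\mathfrak g)={\bf D}/\mathcal I$.

\section{Moduli spaces of $\G$-local systems}

\subsection{Punctured disks}

Let $\nu\in\{1,2\}$. We draw the marked points of $\odot_\nu$ at the top and the bottom. Transporting the left pinning to the right one past these points gives $b_1\in\B_+$ and $b_2\in\B_-$. As in \cite[\S4.2]{Sh1}, a point of $\sP_\nu$ consists of $(b_1,b_2)$, Borel subgroups $\B_1,\dots,\B_\nu$, and a factorization $b_1b_2^{-1}=g_1\cdots g_\nu$ with $g_s\in\B_s$. We regard $\cO(\B_+\times\B_-)$ as a subring of $\cO(\sP_\nu)$.

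Write $b_1=u_1h_1$ and $b_2=h_2u_2$, with $u_s$ unipotent and $h_s$ in the Cartan subgroup. Let $\chi_i,\chi_i^-$ be the additive characters given by the pinning, and set
\[
\ov E_i=\chi_i(u_1),\qquad \ov F_i=\chi_i^-(u_2),\qquad \ov K_i=\alpha_i(h_1),\qquad \ov K{}'_i=\alpha_i(h_2).
\]

\subsection{Cluster Poisson structures}

A seed of $\sP_\nu$ is amalgamated from a triangulation, with a distinguished vertex and a reduced word of $w_0$ in each triangle. All these seeds are mutation equivalent \cite{GS}. Changing the choices in one triangle requires only mutations inside it. We use the following known facts.

\begin{enumerate}
\item[(F1)] The cluster Poisson algebra of $\sP_1$ is $\cO(\sP_1)$, and $\cO(\sP_1)^W=\cO(\B_+\times\B_-)$ \cite[Theorem 1.1, \S4.2]{Sh1}.

\item[(F2)] The braid group acts on $\sP_\nu$, and $W$ acts on $\sP_1$, by commuting quasi-cluster transformations \cite{GS}. On $\cO(\B_+\times\B_-)$, the braid generator $\sigma_i$ acts by the semiclassical limit of $T_i$, up to conventional signs in the images of $\ov E_j,\ov F_j$ for $j\neq i$. The semiclassical root vectors are, up to sign, the coordinates of $u_1,u_2$ in their factorizations into root subgroups. See \cite[\S4.3]{Sh1} and \cite[\S7]{DKP}.

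\item[(F3)] Suppose that no diagonal joins the top point to itself, and that this point is distinguished in all triangles containing it. The quiver vertices in these triangles, except those on the sides opposite the top point, form one \emph{row} for each simple root. Row $i$ is a linearly oriented chain $j_0,\dots,j_s$ from a frozen vertex $L_i$ on the left boundary to a frozen vertex $R_i$ on the right. It meets each diagonal at the top point once.

The element $b_1$ is a product, read from left to right. It has a factor $\varpi_i^\vee(x_j)$ for each vertex $j$ of row $i$, and a root element ${\sf x}_i(1)$ for each letter $i$ of the reduced words. Hence
\begin{equation}\label{row}
\ov E_i=\sum_{t=0}^{s-1}x_{j_0}\cdots x_{j_t},\qquad \ov K_i=x_{j_0}\cdots x_{j_s}.
\end{equation}
The same holds at the bottom point for $b_2$, ${\sf y}_i(1)$, $\ov F_i$ and $\ov K{}_i'$, with rows numbered from $R_i$ to $L_i$. See \cite{FG1,GS,IO}.
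\end{enumerate}

Mutating at $j_{s-1},\dots,j_1$ in turn shortens the row in \eqref{row} to its two ends. So there are two seeds in which, respectively,
\begin{equation}\label{short}
(\ov E_i,\ov K_i)=(x_{L_i},\,x_{L_i}x_{R_i}),\qquad (\ov F_i,\ov K{}_i')=(x_{R_i},\,x_{L_i}x_{R_i}).
\end{equation}
These functions, and the inverses of $\ov K_i,\ov K{}'_i$, are regular, hence Laurent in all seeds \cite[Theorem 1.1]{Sh1}. A monomial $x^m$ with this property has $\omega(m,e_k)\ge0$ for all mutable $k$. So each of them is the limit of a quantum theta function. We denote these by $\kappa_\nu(E_i)$, $\kappa_\nu(F_i)$, $\kappa_\nu(K_i)$ and $\kappa_\nu(K_i')$. By Proposition \ref{pos} and $\ast$-invariance, \eqref{row} holds for them with normalized monomials $X^m$.

\begin{enumerate}
\item[(F4)] These elements define a homomorphism $\kappa_1:\cD\to\cO_q(\sP_1)\otimes\Q(v)$ \cite{GS,Ip}.
\end{enumerate}

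Under $\kappa_1$, the weight becomes the exponent of the frozen variables. The image is $W$-invariant, since $W$ permutes the theta functions and fixes the limits of the generators.

Now triangulate $\odot_2$ using the arc from top to bottom between the punctures. Amalgamation along this arc embeds the quantum torus of $\odot_2$ into the tensor square of that of $\odot_1$. Denote the embedding by $\gamma$.

\begin{lemma}\label{cut}
The map $\gamma$ takes each element of $\Theta(\sP_2)$ to an $R_+$-combination of products $\theta\otimes\theta'$. The map $\kappa_2$ extends to a homomorphism on $\cD$, and $\gamma\kappa_2=(\kappa_1\otimes\kappa_1)\Delta$.
\end{lemma}

\begin{proof}
Freeze the vertices on the arc. Then $\gamma$ is an isometric embedding of lattices that is bijective on mutable basis vectors. So it maps the theta functions of the frozen seed to products $\theta\otimes\theta'$, and Corollary \ref{cor}(2) applies. The stated identity holds on generators by \eqref{row}. Since $\gamma$ is injective, the relations of $\cD$ follow from (F4).
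\end{proof}

\section{Proofs}

\subsection{Braid group action}

We also write $\sigma_i$ for the quantization of the braid generator.

\begin{lemma}\label{braid}
We have $\sigma_i\kappa_\nu=\kappa_\nu T_i$. Hence $\kappa_\nu(P)$ is a theta-positive Laurent polynomial for every PBW monomial $P$.
\end{lemma}

\begin{proof}
On $K_j,K_j',E_i,F_i$, both sides give theta functions by Proposition \ref{std}, and their limits agree by (F2).

Let $j\ne i$. Choose a seed with $\kappa_\nu(E_i)=X^a$, and let $\Sigma^\circ$ be obtained by freezing the $k$ with $\omega(a,e_k)>0$. Its theta functions are homogeneous for $a^\vee$. So, by Corollary \ref{cor}(2), the $a^\vee$-homogeneous components of $\kappa_\nu(E_j)$ are theta-positive for $\Sigma^\circ$.

By \eqref{serre}, these components $Y_0,\dots,Y_c$ satisfy ${\sf R}Y_s=q_i^{c-2s}{\sf L}Y_s$. Then \eqref{Ti} gives
\[
\kappa_\nu(T_iE_j)=q_i^{c^2/2}X^{ca}\,Y_0 .
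\]
This element is $\ast$-invariant and theta-positive for $\Sigma^\circ$. By (F2), it has the same limit as the theta function $\sigma_i\kappa_\nu(E_j)$; no sign can occur, as both limits are positive. So $\sigma_i\kappa_\nu(E_j)$ is homogeneous for $a^\vee$, and it is a theta function of $\Sigma^\circ$ by Corollary \ref{cor}(2). The two elements are equal by Corollary \ref{cor}(3).

The case of $F_j$ is the same. It follows that root vectors map to theta functions, which gives the last claim.
\end{proof}

\begin{lemma}\label{DT}
For $Z\in\{E_i,F_i,K_i,K_i'\}$, we have $\Ad(g)\kappa_\nu(Z)=\iota\kappa_\nu(T_i^{-1}Z)$ in every seed.
\end{lemma}

\begin{proof}
For $K_i$ and $K_i'$, both sides equal $\kappa_\nu(Z)$. By \eqref{short} and Proposition \ref{std}(2), $\kappa_\nu(E_i)=\theta_{e_{L_i}}$ in every seed. In the second seed of \eqref{short}, the element $T_i^{-1}E_i=q_i^{-1}F_iK_i'^{-1}$ maps to $X^{-e_{L_i}}$. Since this monomial lies in $\cO_q(\sP_\nu)$, we have $\omega(e_{L_i},e_k)\le0$ for all mutable $k$. The identity for $E_i$ holds in this seed by Proposition \ref{std}(1), and in all seeds by Proposition \ref{std}(3). The case of $F_i$ is symmetric.
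\end{proof}

\subsection{The basis}

For a $W$-orbit $o\subset\Theta(\sP_1)$, let $\theta_o$ be the sum of its elements.

\begin{proposition}\label{basis}
The map $\kappa_1$ is injective, and the $\theta_o$ form an $R$-basis of $\kappa_1({\bf D})$.
\end{proposition}

\begin{proof}
By Lemma \ref{braid}, $\kappa_1(P)=\sum_oM_{P,o}\theta_o$ with $M_{P,o}\in R_+$. By (F1) and (F2), the limits $\ov P$ of the $\kappa_1(P)$ form a basis of $\cO(\sP_1)^W$. So every orbit occurs. We show that $M$ is triangular with powers of $v$ on the diagonal.

Triangulate $\odot_1$ by joining the puncture to both marked points. Distinguish the top point in the left triangle and the bottom point in the right one. Let $x_i$ and $x_i'$ be the coordinates on the upper and lower diagonals. By (F3), $\ov K_i/x_i$ and $\ov K{}_i'/x_i'$ are monomials in the other coordinates, and the root vectors are polynomial in $x,x'$. At $x=x'=0$, the elements $u_1$ and $u_2$ become products of ${\sf x}_i(t)$'s and of ${\sf y}_i(t)$'s along reduced words of $w_0$, with independent monomials as parameters. Over any field, such products are dense in the unipotent groups. Therefore:
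\begin{enumerate}
\item[(a)] the $\ov P$ remain linearly independent modulo every prime;
\item[(b)] the order in $x_i$ of $f\in\cO(\B_+\times\B_-)$ is the lowest power of $\ov K_i$ in its PBW expansion, and likewise for $x_i'$ and $\ov K{}_i'$.
\end{enumerate}

Let ${\rm ord}(f)$ be the vector of the orders in all $x_i,x_i'$ of the functions $(\sigma_{i_1}\cdots\sigma_{i_s})^{-1}f$, $0\le s\le N$. Consider the rotated word $(i_2,\dots,i_N,i_1^\ast)$, where $\alpha_{i^\ast}=-w_0\alpha_i$. Its last root vectors are $\ov E_{i_1}$ and $\ov F_{i_1}$. The map $\sigma_{i_1}^{-1}$ sends $\ov E_{i_1}$ to $\ov F_{i_1}/\ov K{}'_{i_1}$ and $\ov F_{i_1}$ to $\ov E_{i_1}/\ov K_{i_1}$. It sends the other root vectors to those of the rotated word. So it maps one PBW basis of $\cO(\B_+\times\B_-)$ to another.

Iterating and using (b), we see that ${\rm ord}(f)$ is the componentwise minimum of ${\rm ord}(\ov P)$ over the $\ov P$ occurring in $f$. Also, ${\rm ord}(\ov P)$ determines $P$. Indeed, the entries for $s=0$ give its Cartan part, and their change at step $s$ gives the exponents of the $s$th root vectors.

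Write $P'\succeq P$ if the weights agree and ${\rm ord}(\ov{P'})\ge{\rm ord}(\ov P)$. This is a partial order. Only finitely many $P'$ lie above a given $P$, since their weight is fixed and their Cartan exponents are bounded below. If $M_{P,o}\ne0$, then ${\rm ord}(\ov\theta_o)\ge{\rm ord}(\ov P)$ by positivity. So $\ov\theta_o$ is a combination of $\ov{P'}$ with $P'\succeq P$.

Let $S$ be a finite upward closed set of monomials. The $\ov P$ with $P\in S$ then span the same space as the $\ov\theta_o$ occurring in them. Hence exactly $|S|$ orbits occur. Building $S$ one monomial at a time shows that the block of $M$ over $S$ is triangular with nonzero diagonal.

By (a), the inverse of this block at $v=1$ is integral. So the diagonal entries are elements of $R_+$ with value $1$ at $v=1$, that is, powers of $v$.
\end{proof}

\subsection{Splitting the puncture and proof of Theorem \ref{main3}}

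Slit $\odot_1$ along its upper diagonal and insert a punctured bigon made of two triangles. This gives a triangulation of $\odot_2$.
\begin{center}
\begin{tikzpicture}[scale=0.65]
\draw (0,0) circle (2);
\draw (0,2)--(0,-2);
\draw[fill=white] (0,-0.7) circle (0.1);
\fill[red] (0,2) circle (0.09) (0,-2) circle (0.09);
\draw[-latex,thick] (2.8,0)--(4.2,0);
\begin{scope}[shift={(7,0)}]
\draw (0,0) circle (2);
\draw[fill=gray!25] (0,2) to[bend right=55] (0,-0.7) to[bend right=55] (0,2);
\draw (0,2)--(0,-2);
\draw[fill=white] (0,-0.7) circle (0.1);
\draw[fill=white] (0,0.6) circle (0.1);
\fill[red] (0,2) circle (0.09) (0,-2) circle (0.09);
\end{scope}
\end{tikzpicture}
\end{center}
Distinguish the top point in every triangle, and let $\Lambda_1,\Lambda_2$ be the lattices of the two seeds. In this section $g,a_m,\theta_m$ refer to $\odot_2$, and $g^{(1)},a_m^{(1)},\theta_m^{(1)}$ refer to $\odot_1$.

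In row $i$, the vertex $c_i$ on the slit is replaced by a segment $j_u,\dots,j_w$. Embed $\Lambda_1$ in $\Lambda_2$ by sending $e_{c_i}$ to $e_{j_u}+\dots+e_{j_w}$ and keeping the other basis vectors.

This embedding preserves $\omega$. Indeed, $\omega$ is a sum over triangles, and the new triangles can only change the values $\omega(e_{c_i},e_{c_{j}})$. Such a change would alter the commutation factor of the images of $K_i$ and $K_{j}$, which commute on both surfaces.

Choose a real covector $y_0$ on $\Lambda_2$ that vanishes on $\Lambda_1$ and is negative on the partial sums $e_{j_u}+\dots+e_{j_t}$, $u\le t<w$, of all the segments. We take it generic among such covectors, so that its kernel in $\Lambda_2$ is exactly $\Lambda_1$.

\begin{lemma}\label{contract}
We have $\kappa_2(Z)_{y_0}=\kappa_1(Z)$ for all $Z\in\cD$. Moreover $g_0^{y_0}=g^{(1)}z$, where $z$ is central in the completed quantum torus of $\Lambda_1$.
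\end{lemma}

\begin{proof}
Grade by $y_0$, and let $Z$ be a generator with index $i$. Then $\kappa_2(Z)$ lies in degrees $\le0$, and its part of degree $0$ is $\kappa_1(Z)$. For $E_i$ and $K_i$, this is \eqref{row}. For $F_i$ and $K_i'$, we even have $\kappa_2(Z)=\kappa_1(Z)$. This is because the rows at the bottom point avoid the slit, and mutations inside the two old triangles commute with the embedding.

The same property follows for the product $T_i^{-1}Z$ of generators. Since $\iota$ reverses degrees, Lemma \ref{DT} shows that $\Ad(g)\kappa_2(Z)$ lies in degrees $\ge0$, with part of degree $0$ equal to $\Ad(g^{(1)})\kappa_1(Z)$. Now consider the identity
\[
\Ad(g_0^{y_0})\,\Ad(g_-^{y_0})\kappa_2(Z)=\Ad(g_+^{y_0})^{-1}\Ad(g)\kappa_2(Z).
\]
The left side lies in degrees $\le0$ and the right side in degrees $\ge0$. Both are therefore homogeneous of degree $0$, and
\[
\kappa_2(Z)_{y_0}=\kappa_1(Z),\qquad \Ad(g_0^{y_0})\kappa_1(Z)=\Ad(g^{(1)})\kappa_1(Z).
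\]
These equalities extend from the generators to $\cD$.

Thus $z=(g^{(1)})^{-1}g_0^{y_0}$ is supported on $\Lambda_1^\oplus$ and commutes with $\kappa_1(\cD)$. Fix an additive total order on $\Lambda_1$ refining $|\cdot|$. If $z$ is not central, let $X^n$ be its lowest non-central term. Comparing lowest terms gives $\omega(n,m)=0$ whenever $m$ is the lowest exponent of some $\theta_o$.

Taking lowest exponents defines a valuation on $\mathbb C(\sP_1)$ with value group $\Lambda_1$. The subfield $\mathbb C(\B_+\times\B_-)$ has finite index, so its value group has finite index too. That group is generated by the lowest exponents of the $\theta_o$, since these are distinct. So $\omega(n,\Lambda_1)=0$, a contradiction.
\end{proof}

Let $f$ be a series such that $f_{y_0}$ is supported on $\Lambda_1$, and let $m\in\Lambda_1$. By Lemma \ref{contract} and \eqref{local},
\begin{equation}\label{near}
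a_m^{(1)}(f_{y_0})=[X^m]f_{y_0+\epsilon m^\vee}\qquad(0<\epsilon\ll1).
\end{equation}
By \eqref{far}, the other end of the ray $y_0+tm^\vee$ computes $a_m(f)$. We compare the two ends. Let $\Gamma$ be the set of $m\in\Lambda_2$ such that $\theta_m$ occurs in $\kappa_2(P)$ for some PBW monomial $P$.

\begin{lemma}\label{ray}
For $m\in\Gamma$, the series $(\theta_m)_{y_0}$ is supported on $\Lambda_1$. In particular $m\in\Lambda_1$. Moreover $a_m(\kappa_2Z)=a_m^{(1)}(\kappa_1Z)$ for all $Z\in\cD$.
\end{lemma}

\begin{proof}
Let $\theta_m$ occur in $\kappa_2(P)$. For $L\ge1$, the element $\kappa_2(P)^L$ is theta-positive and contains $\theta_{Lm}$. By Lemma \ref{contract} and Corollary \ref{cor}(1), $(\theta_{Lm})_{y_0}$ is supported on $\Lambda_1$.

Work up to an arbitrary order $K$. Let $y=y_0+\epsilon m^\vee+\eta$, where $\eta$ is generic and much smaller than $\epsilon$. By \eqref{local}, $(\theta_{Lm})_y$ is still supported on $\Lambda_1$ up to order $K$. By \eqref{inv}, the perturbation $\eta$ does not change the coefficient in \eqref{near}. So it suffices to prove that
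\[
\Phi:=g_-^y\,(g_-^{y+tm^\vee})^{-1}\equiv1\qquad(t\gg0).
\]
The element $\Phi$ is a product of the walls crossed by the ray $y+tm^\vee$, or of their inverses. Each hyperplane $n^\perp$ is crossed at most once, and only if $\omega(m,n)\ne0$ and $y_0(n)\ne0$.

Take $L\gg0$. For $n\in\Lambda_2^\oplus$ with $|n|\le K$, \eqref{local} gives $g_-^{(Lm+n)^\vee}\equiv h\,g_-^{m^\vee}$, where $h$ commutes with $X^{Lm}$. The definition of theta functions then gives $\theta_{Lm}\equiv\Ad(g_-^{m^\vee})^{-1}X^{Lm}$. For the same reason $(\theta_{Lm})_{y+tm^\vee}\equiv X^{Lm}$. Hence
\[
(\theta_{Lm})_y\equiv\Ad(\Phi)X^{Lm}.
\]
Suppose that a crossed wall is nontrivial, and let $X^n$ be a nonconstant term of least degree among all crossed walls. Since $\omega(m,n)\ne0$, the monomial $X^{Lm+n}$ occurs in $\Ad(\Phi)X^{Lm}$. Since $y_0(n)\ne0$, its exponent is not in $\Lambda_1$. This is a contradiction.
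\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $b=\kappa_1^{-1}(\theta_o)$. The PBW monomials span $\cD$, so $a_m(\kappa_2b)=0$ for $m\notin\Gamma$. Lemma \ref{ray} now gives
\begin{equation}\label{sum}
\kappa_2(b)=\sum_{m\in\Gamma,\ \theta_m^{(1)}\in o}\theta_m .
\end{equation}
It remains to show that this sum has one term. By \eqref{near} and Proposition \ref{pos}, each $(\theta_m)_{y_0}$ with $\theta_m$ in \eqref{sum} is theta-positive for $\odot_1$. These series add up to $\theta_o$. So each is the sum over a nonempty subset of $o$.

Set $v=1$. Such a partial sum is algebraic over $\cO(\sP_1)^W$. Applying $\Ad(g_-^{y_0})^{-1}$, we see that $\ov\theta_m$ is algebraic over the subfield $\mathbb C(\B_+\times\B_-)$ of $\mathbb C(\sP_2)$.

For generic $(b_1,b_2,\B_1,\B_2)$, the factorizations $b_1b_2^{-1}=g_1g_2$ form a torsor over the torus $\B_1\cap\B_2$. So the generic fiber of $\sP_2\to\B_+\times\B_-$ is geometrically irreducible, and the subfield is algebraically closed in $\mathbb C(\sP_2)$. Hence $\ov\theta_m$ belongs to it. Applying $\Ad(g_-^{y_0})$ again, we find that the partial sum is $W$-invariant. It is therefore all of $\theta_o$, and \eqref{sum} has one term.

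Finally, $\kappa_2$ is injective by Lemma \ref{contract} and Proposition \ref{basis}. This gives the last assertion of the theorem.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

By Proposition \ref{basis}, the elements $b_o=\kappa_1^{-1}(\theta_o)$ form a basis of ${\bf D}$. Distinct orbits are disjoint. So the coefficient of $b_o$ in an element $Z$ is the coefficient of any $\theta\in o$ in $\kappa_1(Z)$, and similarly for tensors.

The product is therefore positive by Corollary \ref{cor}(1). By Lemma \ref{cut} and Theorem \ref{main3},
\[
(\kappa_1\otimes\kappa_1)\Delta(b_o)=\gamma(\kappa_2b_o)
\]
is an $R_+$-combination of products $\theta\otimes\theta'$. So the coproduct is positive. The $\sigma_i$ permute the theta functions and commute with $W$, so the $T_i$ permute the $b_o$ by Lemma \ref{braid}.

The central elements $K_iK_i'$ generate a free abelian group, which the $T_i$ preserve. By Proposition \ref{std}(1), this group permutes the $b_o$ up to powers of $v$. The powers are trivial by $\ast$-invariance, and the action is free because it shifts weights. The images of the $b_o$ thus form a basis ${\bf\Theta}$ of ${\bf D}/\mathcal I$, with one element for each orbit of the group. Its structure coefficients are sums of those of ${\bf D}$.

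At $v=1$ this is the construction of $\ov\Theta$ in \cite[\S4.4]{Sh1}. Gluing two disks multiplies the pairs $(b_1,b_2)$, so $\Delta$ becomes the group law of $\G^\ast$. \qed

\subsection{Proof of Proposition \ref{pos}}\label{sec.pos}

We reduce to two incoming walls, as in \cite{GHKK,DMa}, by an ordering procedure like that of \cite{Na}. For related work in rank two, see \cite{Ta}.

A \emph{positive factor} of level $\ell$ and exponent $n\in\Lambda^+$ is a series $\Psi^\varepsilon_{v^\ell}(v^cX^n)$. Here $\varepsilon\in\{0,1\}$, $c\in\Z$, and $\ell$ is one of the levels $\ell_k$ and divides $\omega(\Lambda,n)$. Conjugation by such a factor is defined over $R$. It takes $X^m$ to a series over $R_+$ if $\omega(m,n)\ge0$, and its inverse does so if $\omega(m,n)\le0$. Call a product \emph{ordered} if $\omega(n,n')\ge0$ whenever the exponent $n$ stands to the left of $n'$.

\begin{lemma}\label{two}
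Let $A_1,A_2$ be positive factors with exponents $n_1,n_2$ and $\omega(n_1,n_2)>0$. Then $A_2A_1=A_1\Pi A_2$, where $\Pi$ is an ordered product of positive factors with exponents $an_1+bn_2$, $a,b\ge1$, finitely many for each $(a,b)$.
\end{lemma}

\begin{proof}
Reversing products exchanges the roles of the two factors. So we may write $A_1=\Psi_w^\varepsilon(x)$ and $A_2=\Psi_u^\eta(z)$, where $u=w^p$, the number $p$ is $1$ or a prime, and $xz=u^{2k}zx$ with $k\ge1$. Then
\begin{equation}\label{split}
\Psi^\varepsilon_w(x)=\prod_{j=1}^p\Psi_u^\varepsilon(s_jx),\qquad s={\rm diag}(s_j)={\rm diag}(w^{p-1},w^{p-3},\dots,w^{1-p}).
\end{equation}
Let $S_0$ and $S_1$ denote symmetric and exterior powers. For a vector space $V$, put
\[
H_{a,b}(V)=S_\varepsilon^a(V[\xi])\otimes S_\eta^b(\Q[\zeta]).
\]
Place $V\xi^j$ and $\zeta^j$ in degree $2j+1$, and shift the total degree by $-kab$. Let ${\rm ch}$ be the trace of $u^{\deg}s$, and let $Z^{a,b}=u^{kab}z^bx^a$. Then $A_2A_1=\sum{\rm ch}\,H_{a,b}(\Q^p)\,Z^{a,b}$.

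Define a product $H_{a,b}\otimes H_{a',b'}\to H_{a+a',b+b'}$ by first applying $\prod_{i\le a,\,j\le b'}(\zeta_j'-\xi_i)^k$ and then multiplying. It is functorial in $V$. Choose a basis of $V$. Up to signs depending on dimension vectors, $H(V)$ is then the cohomological Hall algebra of the following quiver. There is a vertex of parity $\varepsilon$ for each basis vector, joined by $k$ arrows to one further vertex of parity $\eta$. Each even vertex has one loop. The slope $b/(a+b)$ is a generic stability condition, meaning that the Euler form $\chi$ is symmetric on each slope. We use two theorems.
\begin{itemize}
\item By \cite{FR}, the semistable algebra $H^{ss}_{a,b}$ is the quotient of $H_{a,b}$ by the products whose left factor has smaller slope than the right one. The generating series of $H$ is the ordered product, over all slopes, of the series of $H^{ss}$.
\item By \cite[Theorems A and C]{DMe}, in each dimension vector $H^{ss}$ has a canonical finite dimensional graded subspace ${\rm BPS}$. Let $t=\sum\xi_i+\sum\zeta_j$. On each slope, the symmetrized product maps the free supercommutative algebra on ${\rm BPS}[t]$ bijectively onto $H^{ss}$. The sign for exchanging dimension vectors $\delta,\delta'$ is $(-1)^{\chi(\delta,\delta')}$.
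\end{itemize}

The first theorem shows that $H^{ss}_{a,b}$ is a polynomial functor of degree $a$ in $V$. Its multilinear part has dimension vector $(1,\dots,1;b)$. There ${\rm BPS}$ is stable under the symmetric group, being canonical. By Schur-Weyl duality, it defines a subfunctor $P_{a,b}\subset H^{ss}_{a,b}$.

For our functorial product, the exchange sign on multilinear parts is $(-1)^{\varepsilon aa'+\eta bb'+kab'}$. On a fixed slope this is the Koszul sign for the parity $\varepsilon(a,b)=\varepsilon a+\eta b+kab$. The symmetrized product
\[
\bigotimes_{(a,b)}S_{\varepsilon(a,b)}\big(P_{a,b}[t]\big)\longrightarrow\bigoplus_{(a,b)}H^{ss}_{a,b}
\]
on that slope is a morphism of polynomial functors. It is bijective on multilinear parts, hence bijective. Therefore $A_2A_1$ is an ordered product of factors $\Psi_u^{\varepsilon(a,b)}(u^j\lambda Z^{a,b})$. For fixed $a,b,j$, the scalar $\lambda$ runs over the eigenvalues of $s$ in a polynomial representation of ${\rm GL}_p$ of degree $a$. Setting $z=0$ or $x=0$ shows that the extreme slopes give $A_1$ and $A_2$.

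If $p$ divides $a$, these are positive factors of the level of $A_2$. Otherwise put $\rho(w)=\sum\lambda$. By \eqref{split}, they regroup into positive factors of the level of $A_1$, provided that
\[
\psi=\rho\cdot\frac{w-w^{-1}}{w^p-w^{-p}}\in\N[w^{\pm1}].
\]
We check this by a classical argument, cf.\ \cite{Ha}. If $w^2$ is a primitive $p$th root of unity, then $s$ is conjugate to $w^2s$. So $\rho=w^{2a}\rho$, and $\rho=0$. Thus $\psi=\sum\psi_iw^i$ is a symmetric Laurent polynomial over $\Z$. Since $\rho$ is a character of ${\rm SL}_2$, the coefficient $\psi_{i-p}-\psi_{i+p}$ of $w^i$ in $\rho\cdot(w-w^{-1})$ is non-negative for $i>0$. Hence $\psi_i\ge\psi_{i+2p}\ge\dots\ge0$ for $i\ge0$.
\end{proof}

Consider a finite product of positive factors whose exponents lie in a plane on which $\omega\ne0$. Up to order $K$, we can make it ordered by applying Lemma \ref{two} to adjacent pairs. To see that this stops, give each pair in the wrong order the weight $|n|+|n'|$. One step removes one such pair and creates only pairs of larger weight. So the numbers of pairs of weights $2,3,\dots,2K$ decrease lexicographically. All the original factors survive.

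\begin{lemma}\label{walls}
Up to any order $K$, every wall is a product of positive factors.
\end{lemma}

\begin{proof}
We use induction on $K$. Let $n$ be primitive, let $y\in n^\perp$ be generic, and put $y_t=y+tn^\vee$. For $t\gg0$, \eqref{local}--\eqref{defg} show that $g_0^{y_t}\equiv\Psi_k$ if $n=e_k$, and $g_0^{y_t}\equiv1$ otherwise.

As $t$ decreases, the wall can change only when $y_t$ vanishes on some $n'$ with $|n'|\le K$ and $\omega(n,n')\ne0$. By genericity, $h=g_0^{y_t}$ is then supported on a plane, up to order $K$. Factor $h$ over the rays of this plane, once as an ordered product and once in the reverse order. By \eqref{local}, the factor on the ray of $n'$ is the wall at $y_t-\epsilon n'^\vee$ in the first product, and the wall at $y_t+\epsilon n'^\vee$ in the second.

By induction, the factors of the second product are products of positive factors, up to terms of degree $K$. Those terms are central up to order $K$. Ordering the product shows that $g_0^{y_{t-\epsilon}}$ is $g_0^{y_{t+\epsilon}}$ times positive factors. After finitely many such steps we reach $t=0$.
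\end{proof}

Up to any order, $g_-^y$ is a product of walls and their inverses. So $\Ad(g_-^y)$ is defined over $R$.

Let $f$ be a theta function. We prove that $[X^m]f_y\in R_+$ for all $y$, by induction on $|m|$. Adding to $y$ a small covector that is positive on $\Lambda^+$, we may assume that $y$ is generic. Far out on the ray $y+tm^\vee$, the coefficient is $a_m(f)\in\{0,1\}$.

Moving back across $n^\perp$ applies a wall if $\omega(m,n)>0$, and its inverse if $\omega(m,n)<0$. Only the terms $X^{m-jn}$ with $j\ge0$ contribute to $X^m$, and $\omega(m-jn,n)=\omega(m,n)$. By Lemma \ref{walls}, the coefficient of $X^m$ grows by an $R_+$-combination of coefficients of lower degree. This proves Proposition \ref{pos}. \qed

\subsection{An example}

\begin{example}
For $\mathfrak{sl}_2$, the basis ${\bf\Theta}$ is listed at the end of \cite{Sh1}. It contains $E$, $F$, $K^{\pm1}$, $qKF$, $q^{-1}EK^{-1}$ and the Casimir element $C=EF-qK^{-1}-q^{-1}K$. On $\sP_1$, the element $C$ is a sum of two theta functions. The negative terms in its definition cancel in the coproduct:
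\[
\Delta C=C\otimes K^{-1}+K\otimes C+E\otimes F+qKF\otimes q^{-1}EK^{-1}+(q+q^{-1})\,K\otimes K^{-1}.
\]
\end{example}

\begin{remark}
Positivity does not extend to the counit, which sends $C$ to $-q-q^{-1}$, or to the antipode, which sends $E$ to $-K^{-1}E$. Our proof gives no closed formula for the structure coefficients. It also does not compare ${\bf\Theta}$ with the double canonical basis of \cite{BG} in higher rank.
\end{remark}

\end{document}
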